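\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\theoremstyle{plain}
\newtheorem*{TAa}{Theorem A1}
\newtheorem*{TAb}{Theorem A2}
\newtheorem*{TAc}{Theorem A3}
\newtheorem*{TB}{Theorem B}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Endpoint estimates for Riesz-Schur transforms]
{Endpoint estimates and optimal growth\\ for Riesz-Schur transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Riesz-Schur transforms are of weak type $(1,1)$ with a
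dimension-free constant, and that both their $L_p$-estimates hold with constants
of the optimal order $\max\{p,p/(p-1)\}$. The direct estimates extend to every
bounded quotient of a difference of vectors by an accretive kernel. We also
obtain a reverse weak type inequality. The proofs rest on an obstacle
decomposition with a potential of low rank. As applications, we prove Meyer's
lower estimate for all symmetric noncommutative Markov semigroups, bound
divided differences of H\"older functions on $S_p$ for all $1<p<\infty$, and
find the optimal growth in two known criteria for Schur multipliers.
\end{abstract}

\maketitle

\section*{Introduction}

A symbol $M:\Gamma\times\Gamma\to\C$ acts on matrices over an index set $\Gamma$
as the Schur multiplier $S_M(x)=(M(j,k)x_{jk})$. Grothendieck and Haagerup
characterized its boundedness on $\mathcal B(\ell_2(\Gamma))$, see
\cite[Chapter 5]{Pi}. On the Schatten classes $S_p$ one relies on sufficient
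conditions, such as those for divided differences of Lipschitz functions
\cite{PS} or for symbols of H\"ormander-Mikhlin type \cite{CGPT}. At $p=1$ these
two classes satisfy a weak type inequality. The first case is the solution of
the Nazarov-Peller conjecture \cite{CPSZ}. The second is a recent theorem of Tian
\cite{T}, with constants depending on the dimension.

Dimension-free $L_p$-estimates for Riesz transforms begin with the work of
Gundy-Varopoulos, Stein and Meyer \cite{GV,S,M}. They were extended to discrete
and noncommutative settings in \cite{LP,JM,JMP}. Gonz\'alez-P\'erez, Parcet,
P\'erez-Garc\'ia and Ricard \cite{GPPR} found their nontrigonometric form. Given
vectors $(u_j)_{j\in\Gamma}$ in a Hilbert space $\HH$ and a matrix
$x=\sum x_{jk}\otimes e_{jk}$, set
$$\RR_ux=\sum_{j,k}x_{jk}\otimes e_{jk}\otimes\frac{u_j-u_k}{\|u_j-u_k\|}
\quad\mbox{and}\quad \mathsf Ex=\sum_{u_j=u_k}x_{jk}\otimes e_{jk},$$
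with $0/0=0$. By \cite[Theorem A]{GPPR}, the map $\RR_u$ sends $L_p$ to the
square function space $RC_p$ with constant $c_p=\max\{p,(p')^{3/2}\}$, and the
reverse estimate holds with constant $c_{p'}$. Here $p'=p/(p-1)$. The exponent
$3/2$ already appears in \cite{JMP}, where the problem of the optimal growth is
raised. Neither paper gives a dimension-free estimate at $p=1$.

Our first result provides both. Throughout, $p^*=\max\{p,p'\}$ and $\lesssim$
hides an absolute constant. Matrices are finitely supported, with coefficients
in the relevant $L_p$-space of a semifinite von Neumann algebra $(\M,\tau)$. We
fix a real Hilbert space $\HH_\R$ whose complexification is $\HH$. The row and
column norms are recalled in Section \ref{S1}.

\begin{TAa}
The following estimates hold for every $\Gamma$, $\HH$, $u$ and $\M$.
\begin{itemize}
\item[i)] \emph{Optimal growth.} If $1<p<\infty$, then
$$\|\RR_ux\|_{RC_p}\lesssim p^*\|x\|_p\quad\mbox{and}\quad
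\|x-\mathsf Ex\|_p\lesssim p^*\|\RR_ux\|_{RC_p}.$$
In both inequalities the order $p^*$ is optimal as $p\to1$ and as $p\to\infty$.
\item[ii)] \emph{Weak type $(1,1)$.} We have
$\|\RR_ux\|_{R_{1,\infty}+C_{1,\infty}}\lesssim\|x\|_1$.
\item[iii)] \emph{Reverse weak type.} If the vectors $u_j$ lie in $\HH_\R$, then
$$\|x-\mathsf Ex\|_{1,\infty}\lesssim
\min\big\{\|\RR_ux\|_{R_1},\|\RR_ux\|_{C_1}\big\}.$$
\end{itemize}
\end{TAa}

The direct estimates do not require the denominator to be the norm of the
numerator. Call $\psi:\Gamma\times\Gamma\to\C$ \emph{accretive} if $e^{-t\psi}$
is a contractive Schur multiplier on $\mathcal B(\ell_2(\Gamma))$ for all $t>0$.
By Schoenberg's theorem, metrics of negative type are accretive. So is
$\|a_j-b_k\|^\alpha$ for vectors $a_j,b_k$ in a Hilbert space and
$0<\alpha\le2$. Another example is $\ii(a_j-b_k)$ for real numbers $a_j,b_k$.

\begin{TAb}
Let $\psi$ be accretive and let $u_j,u_k'\in\HH$ satisfy
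$\|u_j-u_k'\|\le|\psi(j,k)|$. Set
$$\RR x=\sum_{j,k}x_{jk}\otimes e_{jk}\otimes\frac{u_j-u_k'}{\psi(j,k)}.$$
Then $\|\RR x\|_{R_{1,\infty}+C_{1,\infty}}\lesssim\|x\|_1$, and
$\|\RR x\|_{RC_p}\lesssim p^*\|x\|_p$ for $1<p<\infty$.
\end{TAb}

The method comes from the recent solution by Ouyang, Spector and Stockdale
\cite{OSS} of Stein's problem on the dimension-free weak type of the Euclidean
Riesz transform. They write $f=g+(-\Delta)^{1/2}v$ with $g$ bounded and $v$
supported on a small set, where $\nabla v$ is also supported. This idea has since
been developed for semigroups on measure spaces \cite{CJLL,O,BHV}. Ba\~nuelos,
Hormozi and Volberg \cite{BHV} trace the decomposition back to Br\'ezis and
Strauss \cite{BS}, and construct it by a fixed point argument with soft
thresholding. Our Lemma \ref{obstacle} is the operator form of that construction,
with rank in place of the measure of the support. Commutators are not local, but
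the commutator with an element of low rank is a row plus a column of low rank.
This is enough for Theorem A2. Theorem A1 iii) needs a further argument, based on
a random complex direction.

The same tools apply beyond Schur multipliers. A \emph{symmetric Markov
semigroup} on $(\M,\tau)$ is a weak-$*$ continuous semigroup $T_t=e^{-tA}$ of
normal, unital, completely positive, $\tau$-symmetric maps. Its gradient form is
$\Gamma_A(x,x)=\frac12\big(A(x)^*x+x^*A(x)-A(x^*x)\big)$. Next, let
$\beta:\mathrm G\to\HH_\R$ be a cocycle for an orthogonal action of a discrete
group. Then $\mathrm G$ acts on the probability space $\Omega$ carrying the
standard gaussian process $(W(h))_{h\in\HH_\R}$. As in \cite{JMP}, the associated
Riesz transform takes values in the crossed product
$L_\infty(\Omega)\rtimes\mathrm G$ and is given by
$$\RR_\beta\lambda(g)=\frac{W(\beta(g))}{\|\beta(g)\|}\,\lambda(g).$$

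\begin{TAc}
\leavevmode
\begin{itemize}
\item[i)] Let $e^{-tA}$ be any symmetric Markov semigroup and $2<p<\infty$. If
$x$ is in the $L_p$-domain of $A$ and $x^*x,xx^*$ are in its $L_{p/2}$-domain,
then
$$\|A^{\frac12}x\|_p\lesssim p\,\max\Big\{\big\|\Gamma_A(x,x)^{\frac12}\big\|_p,
\big\|\Gamma_A(x^*,x^*)^{\frac12}\big\|_p\Big\}.$$
\item[ii)] For any discrete group, any cocycle and any finite sum
$x=\sum x_g\lambda(g)$, we have $\|\RR_\beta x\|_{1,\infty}\le4\sqrt2\,\|x\|_1$.
\end{itemize}
\end{TAc}

Junge and Mei \cite{JM} proved the inequality in i), with some constant $c(p)$,
assuming the curvature condition $\Gamma^2\ge0$ and a Markov dilation. We need
neither hypothesis. Part ii) is the endpoint of the estimates in \cite{JMP}, and
it does not require amenability. Our last result concerns scalar symbols.

\begin{TB}
Let $1<p<\infty$.
\begin{itemize}
\item[i)] \emph{A rank criterion.} Let $\psi$ be accretive and let $M$ be a
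bounded symbol vanishing where $\psi$ does. If
$M(j,k)\psi(j,k)=\sum_{i=1}^da_i(j)b_i(k)$, then
$$\|S_Mx\|_{1,\infty}\le2\sqrt d\,\|M\|_\infty\|x\|_1\quad\mbox{and}\quad
\|S_M\|_{\mathrm{cb}(S_p)}\lesssim\sqrt d\,p^*\|M\|_\infty.$$
\item[ii)] \emph{Grothendieck-Haagerup type symbols.} For vectors
$u_j,u_k',w_j,w_k'\in\HH$ and a contraction $\Lambda$ on $\HH$, the symbol
$$M(j,k)=\Big\la\frac{u_j+u_k'}{\|u_j+u_k'\|},
\Lambda\Big(\frac{w_j+w_k'}{\|w_j+w_k'\|}\Big)\Big\ra$$
satisfies $\|S_M\|_{\mathrm{cb}(S_p)}\lesssim(p^*)^2$. This order is optimal.
\item[iii)] \emph{Powers of divided differences.} Let $f:\R\to\R$ be
nondecreasing and Lipschitz, and $0<\gamma<1$. The symbol
$M(s,t)=\big(\frac{f(s)-f(t)}{s-t}\big)^\gamma$, with $M(s,s)=0$, satisfies
$\|S_M\|_{\mathrm{cb}(S_p)}\lesssim p^*\|f\|_{\mathrm{lip}}^\gamma$. This order
is optimal.
\end{itemize}
\end{TB}

The bounds obtained in \cite[Theorem B1 and Remark 3.4]{GPPR} for ii) and iii)
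are $(p^*)^{5/2}$ and $(p^*)^{2-\gamma}$. Part i) with $d=2$ shows that
$$\frac{f(s)-f(t)}{\|s-t\|^\alpha}$$
is of weak type $(1,1)$, and completely $S_p$-bounded for all $1<p<\infty$,
whenever $f$ is $\alpha$-H\"older on a Hilbert space. On the line,
\cite[Corollary 3.4]{CGPT} covers the range
$|\frac1p-\frac12|<\min\{\alpha,\frac12\}$. Taking $\psi(s,t)=\ii(s-t)$ instead,
we recover the estimates for divided differences of \cite{PS,CMPS,CPSZ}, with
weak type constant $2\sqrt2\,\|f\|_{\mathrm{lip}}$. A different criterion, in
terms of ranks across the cuts of a tree, appears in \cite{T}.

One endpoint question is left open. We do not know whether the minimum in Theorem
A1 iii) can be replaced by the smaller norm of $R_1+C_1$, nor whether complex
vectors are allowed there. See Remark \ref{open}.

\section{Low rank decompositions in $L_p$-spaces}\label{S1}

Let $(\N,\tau)$ be a semifinite von Neumann algebra and put
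$\A=L_1(\N)\cap\N$. We write $\ell(v)$ and $r(v)$ for the left and right supports
of $v$, and $\rk v=\tau(\ell(v))=\tau(r(v))$. Rank is subadditive and does not
increase under multiplication. We use the following facts on the generalized
singular values $\mu_t$, see \cite{FK}:
\begin{equation}\label{mu}
\mu_{s+t}(x+y)\le\mu_s(x)+\mu_t(y),\qquad
\mu_t(x)\le t^{-\frac1q}\|x\|_q,\qquad
\mu_t(v)=0\ \mbox{ if }\ t\ge\rk v.
\end{equation}
Moreover, $\mu_t$ is lower semicontinuous for convergence in measure. Set
$$\|x\|_{1,\infty}=\sup_{t>0}t\mu_t(x)\quad\mbox{and}\quad
x^\sharp(s)=\Big(\frac1s\int_0^s\mu_t(x)^2\,dt\Big)^{\frac12}.$$
The function $x^\sharp$ is nonincreasing and $\mu_s(x)\le x^\sharp(s)$. If $e$ is
a projection with $\tau(e)\le s$, then
\begin{equation}\label{sharp}
\max\{\|xe\|_2,\|ex\|_2\}\le\sqrt s\,x^\sharp(s).
\end{equation}

\subsection{Rows and columns}

Fix an orthonormal basis $(e_h)$ of $\HH_\R$. Given a finite sum
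$F=\sum_{h=1}^nF_h\otimes e_h$, put $|F|_c=(\sum F_h^*F_h)^{1/2}$ and
$|F|_r=(\sum F_hF_h^*)^{1/2}$. The norms of $F$ in $C_p$ and $C_{1,\infty}$ are
those of $|F|_c$ in $L_p$ and $L_{1,\infty}$. Rows are defined likewise with
$|F|_r$. As usual, $RC_p=R_p+C_p$ for $p\le2$ and $RC_p=R_p\cap C_p$ for $p\ge2$.
The dual of $RC_p$ is $RC_{p'}$ under the bracket $\sum\tau(F_h^*G_h)$, and
contractions of $\HH$ act contractively on $RC_p$. To regard $F$ as a column
means to identify it with $\sum F_h\otimes e_{h1}\in M_n(\N)$. Its right support
is then a projection in $\N$.

\subsection{The obstacle decomposition}

We call $L$ \emph{admissible} if $L=c(1-T)$, where $c>0$ and $T:\A\to\A$ is a
linear map such that, for some $\theta<1$,
$$\|Tx\|_q\le\theta\|x\|_q\quad\mbox{for}\quad q=1,2,\infty.$$
Such a map is invertible on $\A$ and on $L_2(\N)$. No positivity is assumed.

\begin{lemma}\label{obstacle}
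Let $L$ be admissible, $x\in\A$ and $\lambda>0$. Then $x=y+Lv$ for some
$y,v\in\A$ satisfying
$$\|y\|_2^2\le\lambda\|x\|_1\quad\mbox{and}\quad\rk v\le\|x\|_1/\lambda.$$
\end{lemma}

\begin{proof}
For $z\in L_2(\N)$ with polar decomposition $z=w|z|$, set
$$Pz=w\min(|z|,\lambda)\quad\mbox{and}\quad Qz=z-Pz=w(|z|-\lambda)_+.$$
Note that $Qz\in L_1(\N)$. For any other $z'\in L_2(\N)$ we have
$$\mathrm{Re}\,\tau\big((Qz)^*Pz'\big)\le\lambda\|Qz\|_1=\tau\big((Qz)^*Pz\big).$$
Adding the inequality with $z$ and $z'$ exchanged gives
$\mathrm{Re}\la Qz-Qz',Pz-Pz'\ra\ge0$. Since $P+Q$ is the identity, $Q$ is
$1$-Lipschitz on $L_2(\N)$.

Therefore the sequence $z_0=0$, $z_{m+1}=x+TQz_m$ converges in $L_2(\N)$ to a
solution of $z=x+TQz$. By induction $\|z_m\|_q\le\|x\|_q/(1-\theta)$ for
$q=1,\infty$, so $z\in\A$. Put $y=Pz$ and $v=Qz/c$. Then $x=y+Lv$ and
$$\|y\|_1+\|Qz\|_1=\|z\|_1\le\|x\|_1+\|Qz\|_1.$$
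Hence $\|y\|_1\le\|x\|_1$. The first estimate follows because
$\|y\|_\infty\le\lambda$. The second holds because $|y|\ge\lambda\,r(v)$.
\end{proof}

Suppose that $L\otimes\mathrm{id}$ is admissible on $M_n(\N)$ and that $x$ is a
column. Multiplying on the right by $e_{11}$, we may then take $y$ and $v$ to be
columns.

\begin{lemma}\label{atoms}
Let $L$ be admissible and let $x\in\A$ satisfy $\|x\|_1\le s$ and
$\|x\|_2^2\le s$. Put $s_m=2^{m+2}s$. Then $x=\sum_{m\ge0}Lv_m$ in $L_2(\N)$,
where $v_m\in\A$ and
$$\rk v_m\le s_m,\qquad\|Lv_m\|_2\le4s/\sqrt{s_m}.$$
\end{lemma}

\begin{proof}
Let $y_0=x$ and $w_0=0$. For $m\ge1$, write $x=y_m+Lw_m$ by Lemma \ref{obstacle}
with $\lambda=2^{-m}$. Then $\|y_m\|_2^2\le2^{-m}s$ and $\rk w_m\le2^ms$ for all
$m\ge0$. Take $v_m=w_{m+1}-w_m$, so that $Lv_m=y_m-y_{m+1}$.
\end{proof}

\subsection{From rank to norm estimates}

The next two lemmas turn these decompositions into weak and strong inequalities.

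\begin{lemma}\label{weak}
Let $L$ be admissible and let $S:L_2(\N)\to L_2(\N')$ have norm at most $K$,
where $\N'$ is semifinite. If $\rk(SLv)\le d\rk v$ for all $v\in\A$, then
$\|Sx\|_{1,\infty}\le2\sqrt d\,K\|x\|_1$ for all $x\in\A$.
\end{lemma}

\begin{proof}
Let $\|x\|_1=1$ and $s>0$. Lemma \ref{obstacle} with $\lambda=1/s$ and \eqref{mu}
give
$$\mu_{2ds}(Sx)\le\mu_{ds}(Sy)\le K/(s\sqrt d).\qedhere$$
\end{proof}

\begin{lemma}\label{strong}
Let $L$ be admissible, $z\in\A$ and $2<q<\infty$. Let $y_1,y_2$ belong to a
noncommutative $L_q$-space. Assume that
$$|\tau(z^*Lv)|\le\sqrt\sigma\,\|Lv\|_2\,
\big(y_1^\sharp(\sigma)+y_2^\sharp(\sigma)\big)$$
whenever $v\in\A$, $\sigma>0$ and $\rk v\le\sigma$. Then
$\|z\|_q\lesssim q\,(\|y_1\|_q+\|y_2\|_q)$.
\end{lemma}

\begin{proof}
We may assume $z\neq0$. Fix $s>0$. There is a function $0\le a\le1$ of $|z|$ with
$\tau(a)\le s$ and $\tau(a|z|^2)=s\,z^\sharp(s)^2$. Indeed, take
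$a=1_{(\nu,\infty)}(|z|)+\kappa1_{\{\nu\}}(|z|)$ with $\nu=\mu_s(z)$ and a
suitable $\kappa\in[0,1]$. The element $x=za/z^\sharp(s)$ satisfies
$\|x\|_2^2\le s$ and, by the Cauchy-Schwarz inequality, $\|x\|_1\le s$. Also
$\tau(z^*x)=s\,z^\sharp(s)$. With $Y=y_1^\sharp+y_2^\sharp$, Lemma \ref{atoms}
and the hypothesis give
$$z^\sharp(s)\le4\sum_{m\ge0}Y(2^{m+2}s).$$
Taking norms in $L_q(0,\infty)$, we obtain
$\|z^\sharp\|_q\le4(1-2^{-1/q})^{-1}\|Y\|_q\lesssim q\|Y\|_q$.

Let $\rho=q/2$. Hardy's inequality gives
$\|y_i^\sharp\|_q\le(\rho')^{1/2}\|y_i\|_q$. To compensate for this factor near
$q=2$ we use Renaud's reverse inequality \cite{R}. If $h\ge0$ is nonincreasing,
then
$$\Big(\int_0^sh\Big)^\rho=\rho\int_0^s\Big(\int_0^th\Big)^{\rho-1}h(t)\,dt
\ge\rho\int_0^st^{\rho-1}h(t)^\rho\,dt.$$
Take $h=\mu(z)^2$, multiply by $s^{-\rho}$ and integrate in $s$. This yields
$\|z^\sharp\|_q\ge(\rho')^{1/q}\|z\|_q$. We conclude because
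$(\rho')^{1/2-1/q}=(\rho')^{1/(2\rho')}\le2$.
\end{proof}

\section{Square function inequalities and their endpoints}

We first prove Theorem A2 and deduce Theorem A1 i) and ii). We then turn to the
reverse endpoint, and finally to Markov semigroups and cocycles.

\subsection{Riesz-Schur transforms}\label{S21}

We may assume that $\Gamma$ is finite and $\dim\HH=n<\infty$. Let
$\N=\M\otimes\mathcal B(\ell_2(\Gamma))$. By density we may take $x\in\A$. The
symbol of a contractive Schur multiplier has the form $\la\xi_j,\eta_k\ra$ with
vectors of norm at most one \cite[Chapter 5]{Pi}. Such a symbol and its complex
conjugate act contractively on $L_q(M_n(\N))$ for all $1\le q\le\infty$. Thus, if
$\psi$ is accretive and
$$\psi_t=t^{-1}\big(1-e^{-t^2-t\psi}\big),$$
the multipliers $S_{\psi_t}$ and $S_{\psi_t}^*$ are admissible on $\N$ and on
$M_n(\N)$.

Let $M$ be a scalar or vector-valued symbol vanishing where $\psi$ does. Then
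$M\psi/\psi_t\to M$ entrywise as $t\to0$. Since $\Gamma$ is finite, the
multipliers converge in norm on every $L_q$, and the suprema of the symbols
converge. Weak type estimates pass to the limit by lower semicontinuity. For sums
of rows and columns one uses instead
$\|a+b\|_{1,\infty}\le2\|a\|_{1,\infty}+2\|b\|_1$. After dividing the numerators
by a factor tending to one, we may therefore assume that \emph{$L=S_\psi$ and
$L^*$ are admissible on $\N$ and on $M_n(\N)$}.

Let $D_h$ and $D_h'$ be the diagonal matrices with entries $\la e_h,u_j\ra$ and
$\la e_h,u_k'\ra$. Put $\delta_hv=D_hv-vD_h'$ and $\delta v=(\delta_hv)_h$, so
that $\RR=\delta L^{-1}$. Comparing entries, we find
\begin{equation}\label{L2}
\|\delta v\|_2\le\|Lv\|_2,\qquad
\sum_h\|\delta_h^*v\|_2^2\le\|Lv\|_2^2,\qquad
\Big\|\sum_h\delta_h^*V_h\Big\|_2\le\|LV\|_2.
\end{equation}
If $\ell=\ell(v)$ and $r=r(v)$, then $(1-\ell)\delta_h(v)(1-r)=0$. In other words,
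\begin{equation}\label{local}
\delta v=\ell\,\delta(v)+(1-\ell)\,\delta(v)\,r.
\end{equation}

\begin{proof}[\bf Proof of Theorem A2]
\emph{Weak type.} Multiplying $x\neq0$ by a small constant, we may assume that
$\|x\|_2^2\le\|x\|_1=s$. Apply Lemma \ref{atoms}. By \eqref{local} we have
$\RR x=a+b$, where $a=\sum a_m$, $b=\sum b_m$ and
$$a_m=(1-\ell(v_m))\,\delta(v_m)\,r(v_m),\qquad b_m=\ell(v_m)\,\delta(v_m).$$
As a column, $a_m$ has rank at most $s_m$, and $\|a_m\|_2\le4s/\sqrt{s_m}$ by
\eqref{L2}. Given $t>0$, it follows that
$$\rk\Big(\sum_{s_m\le t}a_m\Big)\le2t\quad\mbox{and}\quad
\Big\|\sum_{s_m>t}a_m\Big\|_2\le\frac{14s}{\sqrt t}.$$
Hence $\mu_{3t}(a)\le14s/t$ and $\|a\|_{C_{1,\infty}}\le42\|x\|_1$. The same
argument for rows gives $\|b\|_{R_{1,\infty}}\le42\|x\|_1$.

\emph{The range $1<p\le2$.} The case $p=2$ is \eqref{L2}, so let $q=p'>2$. Take
$F=(F_h)$ with $F_h\in\A$ and put $z=\RR^*F\in\A$. If $\rk v\le\sigma$, then
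\eqref{local}, \eqref{L2} and \eqref{sharp} give
\begin{align*}
|\tau(z^*Lv)|=\Big|\sum_h\tau(F_h^*\delta_hv)\Big|
&\le\|Lv\|_2\big(\|\ell|F|_r\|_2+\||F|_c\,r\|_2\big)\\
&\le\sqrt\sigma\,\|Lv\|_2\big(|F|_r^\sharp(\sigma)+|F|_c^\sharp(\sigma)\big).
\end{align*}
Lemma \ref{strong} yields $\|\RR^*F\|_q\lesssim q\|F\|_{RC_q}$, and we conclude by
duality.

\emph{The range $2<p<\infty$.} Let $V=(V_h)$ be a column over $\A$ with right
support $r$, and suppose $\tau(r)\le\sigma$. Put $G=\sum_h\delta_h^*V_h$. We claim
that
\begin{equation}\label{div}
\|G\|_2\le\|LV\|_2\quad\mbox{and}\quad\|G\|_1\le2\sqrt\sigma\,\|LV\|_2.
\end{equation}
The first estimate is in \eqref{L2}, and it implies
$\|Gr\|_1\le\sqrt\sigma\|LV\|_2$. Write the polar decomposition of $V$ as
$V_h=U_h|V|_c$, with $\sum U_h^*U_h=r$. Then
$$G(1-r)=-\sum_hU_h\,|V|_c\,D_h'^*(1-r).$$
We have $\sum\|U_h\|_2^2\le\sigma$. Moreover,
$$\sum_h\big\||V|_cD_h'^*(1-r)\big\|_2^2
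=\sum_{h,i}\big\|V_iD_h'^*(1-r)\big\|_2^2
=\sum_{h,i}\big\|\delta_h^*(V_i)(1-r)\big\|_2^2\le\|LV\|_2^2.$$
The Cauchy-Schwarz inequality now proves \eqref{div}.

Cutting $|x|$ at the level $\mu_\sigma(x)$, write $x=x_1+x_2$ with
$\|x_1\|_2\le\sqrt\sigma\,x^\sharp(\sigma)$ and
$\|x_2\|_\infty\le x^\sharp(\sigma)$. Schur multipliers commute and
$\|LV\|_2=\|L^*V\|_2$. Thus \eqref{div} gives
$$|\la\RR x,L^*V\ra|=|\tau(x^*G)|\le3\sqrt\sigma\,\|L^*V\|_2\,x^\sharp(\sigma).$$
We apply Lemma \ref{strong} in $M_n(\N)$ to $L^*$ and the column $z=\RR x$. Its
hypothesis only needs to be checked on columns, since $z=ze_{11}$. We get
$\|\RR x\|_{C_p}\lesssim p\|x\|_p$. Taking adjoints of the components of $\RR x$
produces a transform of the same kind applied to $x^*$, with the accretive kernel
$(k,j)\mapsto\overline{\psi(j,k)}$. This gives the estimate in $R_p$.
\end{proof}

\begin{proof}[\bf Proof of Theorem A1 i) and ii)]
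The direct estimates are Theorem A2 for $u'=u$ and $\psi(j,k)=\|u_j-u_k\|$. The
reverse estimate follows from the identity $\RR_u^*\RR_ux=x-\mathsf Ex$, because
$\RR_u^*:RC_p\to L_p$ has norm $\lesssim p^*$ by duality. For optimality take
$\Gamma=\Z$, $\HH=\C$ and $u_j=j$. Then $RC_p=L_p$ and $\RR_u$ has symbol
$\sgn(j-k)$. Its norm on $S_p$ is of order $p^*$, like that of the triangular
truncation \cite{GK}. It is an involution on matrices with zero diagonal, so the
reverse estimate is optimal as well.
\end{proof}

\subsection{The reverse endpoint}

In \eqref{div} we controlled a divergence by the full $L_2$-norm of $LV$. For
gradients we can do better and control it by a curl. Two classical ideas are
involved. One is to study a space of matrices of bounded rank through a generic
element, as in \cite{F}. The other is that the Laplacian of the logarithm of a
homogeneous holomorphic map measures its degree.

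\begin{lemma}\label{curl}
Let $D_1,\dots,D_n\in\N$ and $V_1,\dots,V_n\in\A$. Assume that $V_h=V_hr$ for all
$h$, where $r$ is a projection with $\tau(r)\le s$. Put
$$G=\sum_h[D_h,V_h]\quad\mbox{and}\quad\omega_{hi}=[D_h,V_i]-[D_i,V_h].$$
If $\sum_{h,i}\|\omega_{hi}\|_2^2<K^2$, then $G=G_1+G_2$ with $\rk G_1\le3s$ and
$\|G_2\|_1\le K\sqrt s$.
\end{lemma}

\begin{proof}
For $g\in\C^n$ set $V_g=\sum g_iV_i$, $D_g=\sum g_iD_i$ and
$\omega_{hg}=\sum_ig_i\omega_{hi}$. Let $e_g=1-(r\vee r(rD_g))$. Then
$\tau(1-e_g)\le2s$ and $re_g=rD_ge_g=0$. Consequently
\begin{equation}\label{ids}
Ge_g=-\sum_hV_h\,rD_he_g\quad\mbox{and}\quad V_g\,rD_he_g=-\omega_{hg}e_g.
\end{equation}
Given $\varepsilon>0$, put
$$a_g=\varepsilon(\varepsilon+V_gV_g^*)^{-1}\quad\mbox{and}\quad
b_g=(\varepsilon+V_g^*V_g)^{-1}.$$
Insert $b_g^{1/2}b_g^{-1/2}$ after $V_h$ in the first identity of \eqref{ids}.
Note that
$\|b_g^{-1/2}w\|_2^2=\varepsilon\|w\|_2^2+\|V_gw\|_2^2$ for every $w\in L_2(\N)$.
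Using the second identity of \eqref{ids}, we obtain
$\|a_g^{1/2}Ge_g\|_1\le\sqrt{X(g)Y(g)}$, where
$$X(g)=\sum_h\big\|a_g^{1/2}V_hb_g^{1/2}\big\|_2^2,\qquad
Y(g)=\varepsilon s\sum_h\|D_h\|_\infty^2+\sum_h\|\omega_{hg}\|_2^2.$$

Now let $g$ be a standard complex gaussian vector. For small $\varepsilon$ we have
$\mathbf EY\le K^2$. To estimate $\mathbf EX$, we compute the Wirtinger derivative
$$\frac{\partial}{\partial g_h}(V_gb_g)=(1-V_gb_gV_g^*)V_hb_g=a_gV_hb_g.$$
The functions $\varphi_h(g)=\tau(V_h^*V_gb_g)$ are smooth, and they and their
first derivatives grow at most polynomially. Gaussian integration by parts gives
$$\mathbf EX=\sum_h\mathbf E\frac{\partial\varphi_h}{\partial g_h}
=\sum_h\mathbf E\big(\bar g_h\varphi_h\big)
=\mathbf E\,\tau(V_g^*V_gb_g)\le\tau(r)\le s.$$
Hence $\mathbf E\sqrt{XY}\le K\sqrt s$, and we may fix $g$ such that
$\|a_g^{1/2}Ge_g\|_1\le K\sqrt s$. Let $\ell=\ell(V_g)$. Then $\tau(\ell)\le s$
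and $(1-\ell)a_g^{1/2}=1-\ell$. We take $G_2=(1-\ell)Ge_g$ and
$G_1=\ell G+(1-\ell)G(1-e_g)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem A1 iii)]
We use the reduction and the notation of Section \ref{S21}. Since the vectors are
real, $D_h=D_h'=D_h^*$ and $\delta_h=\delta_h^*=[D_h,\cdot\,]$. Put
$R_h=\delta_hL^{-1}$ and $F=(R_hx)_h$. In the limit of that reduction, $F$ tends
to $\RR_ux$ and $z=\sum_hR_hF_h$ tends to $x-\mathsf Ex$. It therefore suffices to
show that $\|z\|_{1,\infty}\lesssim1$ when $\|F\|_{C_1}=1$. The estimate by the
row norm then follows by taking adjoints.

Fix $s>0$. Lemma \ref{obstacle} gives columns $Y,V$ such that $F=Y+LV$,
$\|Y\|_2^2\le1/s$ and $\rk V\le s$. Thus
$$z=\sum_hR_hY_h+\sum_h[D_h,V_h].$$
The first sum has $L_2$-norm at most $s^{-1/2}$ by \eqref{L2}. Since
$R_hF_i=R_iF_h$, we have
$$[D_h,V_i]-[D_i,V_h]=R_iY_h-R_hY_i.$$
The squared $L_2$-norms of these elements add up to at most $4/s$. So Lemma
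\ref{curl} applies to the second sum with $K^2=5/s$. By \eqref{mu} we get
$\mu_{5s}(z)\le(1+\sqrt5)/s$, and hence $\|z\|_{1,\infty}\le17$.
\end{proof}

\begin{remark}\label{open}
Suppose that $\RR_ux$ is the sum of a row in $R_1$ and a column in $C_1$. The two
summands need not be gradients, so the curl estimate above is not available. A
dimension-free bound for $\RR_u^*:C_1\to L_{1,\infty}$ would give Theorem A1 iii)
with the norm of $R_1+C_1$. We have not been able to prove or disprove such a
bound.
\end{remark}

\subsection{Markov semigroups and cocycles}

For Theorem A3 i) we work with bounded generators. Their derivation is the usual
one from the theory of Dirichlet forms \cite{CS}, and we recall its construction.

\begin{proof}[\bf Proof of Theorem A3 i)]
Take $\N=\M$. Fix $t>0$ and put $T=T_t$ and $B=1-T$. On the bimodule
$\A\otimes\M+\M\otimes\A$, consider the form
$$\la a\otimes b,c\otimes d\ra=\tau\big(b^*T(a^*c)d\big).$$
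It is positive semidefinite by complete positivity. Projections of $\M$ act on
the left and on the right as orthogonal projections. For $v\in\A$ let
$\delta v=(v\otimes1-1\otimes v)/\sqrt2$, which clearly satisfies \eqref{local}.
Let $x,v\in\A$ and let $e$ be a projection. Expanding and using the symmetry of
$T$, we find $\la\delta x,\delta v\ra=\tau(x^*Bv)$ and
$$\|\delta(x)e\|^2=\tau\big(e\,\Gamma_B(x,x)\big),\qquad
\|e\,\delta(x)\|^2=\tau\big(e\,\Gamma_B(x^*,x^*)\big).$$

Write $(1-\zeta)^{1/2}=1-\sum_{k\ge1}c_k\zeta^k$, where $c_k\ge0$ and
$\sum c_k=1$. This expansion shows that $L=(1-\theta T)^{1/2}$ is admissible for
$0<\theta<1$. On $L_2$ we have $0\le T\le1$, so $L$ is self-adjoint and
$\|\delta v\|\le\|Lv\|_2$. Let
$$z=L^{-1}Bx,\qquad y_1=\Gamma_B(x,x)^{\frac12},\qquad
y_2=\Gamma_B(x^*,x^*)^{\frac12}.$$
If $\rk v\le\sigma$, then \eqref{local} and \eqref{sharp} give
$$|\tau(z^*Lv)|=|\la\delta x,\delta v\ra|
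\le\sqrt\sigma\,\|Lv\|_2\big(y_1^\sharp(\sigma)+y_2^\sharp(\sigma)\big).$$
Lemma \ref{strong} yields $\|z\|_p\lesssim p(\|y_1\|_p+\|y_2\|_p)$. As
$\theta\to1$ we have $z\to B^{1/2}x$ in $L_2$, by the spectral theorem. Fatou's
lemma then proves the theorem for the generator $B$ and $x\in\A$. By continuity it
holds for all $x\in L_p$, and by homogeneity it holds for $A_t=(1-T_t)/t$.

Finally, let $x$ be as in the statement and let $t\to0$. The domain assumptions
give $\Gamma_{A_t}(x,x)\to\Gamma_A(x,x)$ in $L_{p/2}$, and likewise for $x^*$.
Moreover,
$$A_t^{\frac12}x=\frac1{2\sqrt\pi}\int_0^\infty
\big(x-e^{-sA_t}x\big)\frac{ds}{s^{3/2}}\longrightarrow A^{\frac12}x
\quad\mbox{in }L_p.$$
Indeed, $e^{-sA_t}x\to e^{-sA}x$ by Hille's exponential formula, and
$\|x-e^{-sA_t}x\|_p$ is at most $\min\{2\|x\|_p,s\|Ax\|_p\}$.
\end{proof}

\begin{proof}[\bf Proof of Theorem A3 ii)]
We use the gaussian deformation of the group algebra. By the cocycle identity,
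$$\pi_t(\lambda(g))=e^{\ii tW(\beta(g))}\lambda(g)$$
defines a trace preserving embedding of $\mathcal L(\mathrm G)$ in
$L_\infty(\Omega)\rtimes\mathrm G$. Let $L$ be the Fourier multiplier with symbol
$t^{-1}(1-e^{-t^2-t\|\beta(g)\|})$. It is admissible by Schoenberg's theorem. Put
$S_t=(\ii t)^{-1}(\pi_t-\pi_0)L^{-1}$. Then $\rk(S_tLv)\le2\rk v$. The elements
$S_t\lambda(g)$ are orthogonal. With $s=t\|\beta(g)\|$, we have
$$\|S_t\lambda(g)\|_2=\frac{\sqrt{2(1-e^{-s^2/2})}}{1-e^{-t^2-s}}\le2,$$
because the numerator is at most $\min\{s,\sqrt2\}\le2(1-e^{-s})$. Lemma
\ref{weak} gives $\|S_tx\|_{1,\infty}\le4\sqrt2\|x\|_1$. It remains to note that
$S_tx\to\RR_\beta x$ in $L_2$ as $t\to0$.
\end{proof}

\section{Criteria for Schur multipliers in Schatten $p$-classes}

All estimates in this section are proved on finite subsets of $\Gamma$ and with
coefficients in an arbitrary $\M$. They are therefore complete bounds.

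\begin{proof}[\bf Proof of Theorem B i)]
The reduction in Section \ref{S21} leaves the product $M\psi$ unchanged. We may
thus assume that $L=S_\psi$ is admissible and $\|M\|_\infty=1$. Regarding $a_i$
and $b_i$ as diagonal matrices, we have $S_MLv=\sum_ia_ivb_i$, whose rank is at
most $d\rk v$. The weak type estimate is then Lemma \ref{weak}.

Let $y\in\A$ and $z=S_{\overline M}\,y$. If $\rk v\le\sigma$, then \eqref{sharp}
gives
$$|\tau(z^*Lv)|=|\tau(y^*S_MLv)|
\le\sqrt{d\sigma}\,y^\sharp(d\sigma)\|Lv\|_2
\le\sqrt{d\sigma}\,y^\sharp(\sigma)\|Lv\|_2.$$
By Lemma \ref{strong}, $S_{\overline M}$ has norm $\lesssim\sqrt d\,q$ on $L_q$
for $q>2$. The pair $(\overline M,\overline\psi)$ satisfies the same hypotheses,
so this also holds for $S_M$. The case $p=2$ is trivial, and the case $p<2$
follows by duality.
\end{proof}

\begin{proof}[\bf Proof of Theorem B ii)]
We use the factorization from \cite{GPPR}. Let $\RR_1$ and $\RR_2$ be the
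transforms with symbols
$$\frac{u_j+u_k'}{\|u_j+u_k'\|}\quad\mbox{and}\quad
\frac{w_j+w_k'}{\|w_j+w_k'\|}.$$
Theorem A2 applies to both. With the scalar product antilinear on the left, we
have $S_M=\RR_1^*(\mathrm{id}\otimes\Lambda)\RR_2$. Hence
$\|S_M\|_{\mathrm{cb}(S_p)}\lesssim(p^*)^2$. For optimality take $\Gamma=\Z^2$,
$\HH=\C$ and $M(j,k)=\sgn(j_1-k_1)\sgn(j_2-k_2)$. Testing on matrices
$x\otimes x$ shows that $\|S_M\|_{S_p\to S_p}\gtrsim(p^*)^2$.
\end{proof}

\begin{proof}[\bf Proof of Theorem B iii)]
Assume $\|f\|_{\mathrm{lip}}=1$. For $s\ne t$ let $m=(f(s)-f(t))/(s-t)$, which
lies in $[0,1]$, and set $m=0$ on the diagonal. We use the formula
$$m^\gamma=\frac{\sin\pi\gamma}{\pi}\int_0^\infty\frac m{m+a}\,a^{\gamma-1}\,da.$$
Put $f_a(s)=f(s)+as$. The symbol
$$\frac m{m+a}=\frac{f(s)-f(t)}{f_a(s)-f_a(t)}$$
is bounded by $1/(1+a)$. Part i), with $d=2$ and $\psi=\ii(f_a(s)-f_a(t))$, bounds
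its multiplier by a constant times $p^*/(1+a)$. Integrating and using the same
formula at $m=1$, we get $\|S_M\|_{\mathrm{cb}(S_p)}\lesssim p^*$.

For optimality take $f(s)=\max\{s,0\}$. Restrict $M$ to the rows $s=N^{2j}$ and
the columns $t=-N^{2k+1}$. As $N\to\infty$, these restrictions converge entrywise
to $1_{j>k}$. The triangular truncation has norm of order $p^*$, which completes
the proof.
\end{proof}

\end{document}
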